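\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\allowdisplaybreaks

\begin{document}

\title[Rough boundary data in time-varying domains]{Parabolic equations with measurable coefficients and rough boundary data in time-varying domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Non-divergence form, singular-degenerate coefficients, parabolic measure, $L_p$ Dirichlet problem, regular parabolic Lipschitz graphs}
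\subjclass[2020]{35K20; 35K67; 35R05; 35R35; 42B37}

\begin{abstract}
We study the Dirichlet problem with $L_p$ data for parabolic equations in non-divergence form above the graph of a $\mathrm{Lip}(1,1/2)$ function $\psi(t,x')$. The coefficients are bounded measurable functions of $(t,x')$, with no continuity or smallness assumed. We prove that the problem is solvable for some finite $p$ if and only if $\psi$ has half a time derivative in parabolic BMO. Thus all these equations have the same admissible domains as the heat equation. Solvability persists when a first-order term of the size of the inverse distance to the boundary is added, under a condition of Fichera type. This covers equations weighted by a power $\alpha<1$ of the distance, and allows $\alpha$ to be a measurable function of $(t,x')$.
\end{abstract}
\maketitle

\section{Introduction}

Parabolic equations whose coefficients blow up or vanish at the boundary describe diffusions with a Bessel-type normal component, and they appear in extension problems for fractional operators. A basic question is how rough the boundary data may be when the coefficients are rough as well. Bekmaganbetov and Dong \cite{BD} studied it in the half space for the operators $x_d^\alpha a_0\partial_t-D_i(x_d^\alpha a_{ij}D_j)$, $\alpha<1$, whose coefficients are measurable functions of $x_d$. They reach data in Besov spaces with orders in $(-1,0]$. Their proof passes to the non-divergence form, which contains the singular term $\alpha x_d^{-1}D_du$, and differentiates the equation in the tangential variables $(t,x')$. They ask what can be done when the coefficients depend on these variables.

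Here we work with the non-divergence form and allow \emph{arbitrary} measurable dependence on $(t,x')$. In exchange we give up dependence on $x_d$. Some restriction is unavoidable, because continuous coefficients depending on all the variables can produce a singular elliptic measure \cite{MMS}. We also let the boundary move, and we determine exactly which boundaries admit $L_p$ data.

Let $d\ge2$ and $\Omega=\{(t,x)\in\R^{d+1}:x_d>\psi(t,x')\}$, where $\psi$ is Lipschitz in $x'$ and $\frac12$-H\"older in $t$. Such a function is called \emph{regular} if $D_t^{1/2}\psi$ belongs to parabolic BMO. We write $\rho$ for a regularized distance to $\partial\Omega$, equal to $x_d$ when $\psi=0$. The $L_p$ Dirichlet problem is called \emph{solvable} if the non-tangential maximal function of the solution is bounded in $L_p$ by the boundary data. The next statement is a special case of the results in Section \ref{sec:main}, where precise definitions are given.

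\begin{thm}\label{thm:simple}
Let $a_{ij}=a_{ij}(t,x')$ be bounded, measurable, and uniformly elliptic.
\begin{itemize}
\item[(i)] The $L_p$ Dirichlet problem for
\[
u_t-a_{ij}(t,x')D_{ij}u=0\quad\text{in }\Omega
\]
is solvable for some $p<\infty$ if and only if $\psi$ is regular.
\item[(ii)] Let $\psi$ be regular, and let $\alpha(t,x')$ be bounded and measurable with $\sup\alpha<1$. Then the $L_p$ Dirichlet problem for
\begin{equation}\label{eq:model}
u_t-a_{ij}D_{ij}u-\frac{\alpha}{\rho}\,a_{ij}D_i\rho\,D_ju=0\quad\text{in }\Omega
\end{equation}
is solvable for all sufficiently large $p$.
\end{itemize}
\end{thm}

For $a_{ij}=\delta_{ij}$ and constant $\alpha$, equation \eqref{eq:model} reads $\rho^\alpha u_t=D_i(\rho^\alpha D_iu)$. In the half space this is the model equation of \cite{BD}, without its zeroth-order term.

For the heat equation, Part (i) has a long history. Kaufman and Wu \cite{KW} showed that caloric measure on a $\mathrm{Lip}(1,1/2)$ graph can be singular. Lewis and Murray \cite{LM} proved that regularity of the graph is sufficient for solvability, and Bortz, Hofmann, Martell, and Nystr\"om \cite{BHMN} proved that it is necessary. For operators in divergence form, sufficiency was extended in \cite{HL} to coefficients and drifts obeying Carleson measure conditions. Necessity was extended in \cite{BFHH} to coefficients whose oscillation obeys an $L_1$ Carleson condition. Such conditions force the oscillation of the coefficients on most Whitney cylinders to be small, whereas ours may oscillate by a fixed amount on Whitney cylinders of arbitrarily many generations. The drift in \eqref{eq:model} violates the Carleson condition as soon as $\alpha\not\equiv0$.

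Measurable coefficients independent of $x_d$ were treated in divergence form by Jerison and Kenig \cite{JK} and by Hofmann, Kenig, Mayboroda, and Pipher \cite{HKMP}. The parabolic case is due to Auscher, Egert, and Nystr\"om \cite{AEN}; see also \cite{Ny}. In those parabolic results the graph does not move. The papers \cite{HKMP,AEN} rest on the solution of the Kato problem, whose non-divergence counterpart in \cite{EHH} requires the global adjoint solution to be an $A_2$ weight. For the non-divergence form, see also \cite{Ri} on Carleson perturbations of elliptic operators and \cite{DP} on singular equations with partially BMO coefficients. We use no Kato estimate.

Our results complement those of \cite{BD} and do not contain them. In particular, the negative orders of \cite{BD} are out of reach in our class.

\begin{proposition}\label{prop:neg}
Let $\psi=0$, $s>0$, and $1<p<\infty$. There are $U_n\in C_0^\infty(\R^d)$ tending to zero in $B^{-s/2,-s}_{p,p}(\R^d)$ such that the bounded solutions of
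\[
u_t=(2+\cos nx_1)^{-1}D_{11}u+\textstyle\sum_{i\ge2}D_{ii}u,\qquad u|_{x_d=0}=U_n,
\]
exceed $1/8$ on a fixed interior cylinder for all large $n$.
\end{proposition}

To see this, note that the bounded solution with data $\cos nx_1$ has the form $w(nx_1,nx_d)$, where $w$ is periodic in its first variable. The integral $\int_0^{2\pi}(2+\cos x_1)w\,dx_1$ is affine and bounded in $x_d$, so it equals $\pi$. By the interior H\"older estimate, $w\to1/4$ as $x_d\to\infty$. Take $U_n=\zeta\cos nx_1$, where $\zeta$ is a cut-off function equal to one on a large cube. By \eqref{eq:decay} below, the cut-off changes the solution on a fixed cylinder by less than $1/16$.

We now describe the proofs. There is a positive adjoint solution $m(t,x')$, which is an $A_\infty$ weight. We average the coefficients against $m$ at the scale $\rho$. The averages vary slowly in the Carleson sense, but they approximate the original coefficients only weakly. For sufficiency we need to pair this weak error with the gradient of a solution. This is possible because solutions become affine at small scales at a power rate in $L_2(m)$ (Lemma \ref{lem:flat}). We apply the resulting averaged equation to $v=-\log u$, as in Moser's work \cite{Mo}, and integrate by parts in the manner of \cite{KP,HL}. Owing to the time lag in the Harnack inequality, $v$ may drop by an arbitrarily large amount across one Whitney cylinder. We show that such drops are confined to thin time slabs and can be absorbed. This gives a lower bound for parabolic measure with no use of doubling or of a boundary Harnack principle, and an iteration modeled on \cite{BL} finishes the proof. For necessity, we glue together solutions of constant coefficient equations that are weakly close to the Green function. We then apply to the glued function a variable coefficient version of the integration by parts of \cite{BHMN}.

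Section \ref{sec:main} contains the definitions and main results. Sections \ref{sec:aux} and \ref{sec:int} prepare the tools. Solvability is proved in Section \ref{sec:suff} and the converse in Section \ref{sec:nec}. Two lemmas on adjoint solutions are proved in Appendix \ref{app}.

\section{Notation and main results}\label{sec:main}

\subsection{Domains, operators, and parabolic measure}
We write $z=(t,x')\in\R^d$ and $X=(t,x)=(z,x_d)\in\R^{d+1}$. The spatial gradient is denoted by $D$, and repeated indices are summed. Both spaces carry the parabolic metric, given by $\|z\|=\max(|t|^{1/2},|x'|)$ and $\|X\|=\max(|t|^{1/2},|x|)$. Its open balls are denoted by $Q_r(z)\subset\R^d$ and $C_r(X)\subset\R^{d+1}$, and we omit the center when it is the origin. Affine functions never depend on $t$. We assume throughout that
\begin{equation}\label{eq:lip}
|\psi(z)-\psi(\tilde z)|\le K\|z-\tilde z\|.
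\end{equation}
The \emph{height} of $X$ is $h(X)=x_d-\psi(z)$. We put
\[
[z,h]=(z,\psi(z)+h),\qquad T_r(z)=\{[\tilde z,h]:\tilde z\in Q_r(z),\ 0<h<r\},
\]
and identify $\partial\Omega$ with $\R^d$. The non-tangential maximal function is $\cN u(z)=\sup\{|u([\tilde z,h])|:\|\tilde z-z\|<h\}$. Let
\[
\beta(z,r)=\frac1r\inf_{l\text{ affine}}\Big(\fint_{Q_r(z)}|\psi-l|^2\Big)^{1/2}\le K .
\]
We call $\psi$ \emph{regular} if, after increasing $K$ if necessary,
\begin{equation}\label{eq:reg}
\int_0^r\int_{Q_r(z_0)}\beta(z,s)^2\,\frac{dz\,ds}{s}\le K|Q_r|\qquad\text{for all $z_0$ and $r$.}
\end{equation}
This is equivalent to the BMO condition in the introduction (see \cite{BHMN} and its references). We use only \eqref{eq:reg}.

Fix $0\le\phi\in C_0^\infty(Q_1)$, even in $x'$, with $\phi(0)>0$ and $\int\phi=1$. Let $P_r$ be convolution with $r^{-d-1}\phi(t/r^2,x'/r)$. Choose $\sigma=\sigma(d,K)\in(0,1)$ so that $|\partial_rP_{\sigma r}\psi|\le1/2$, and define $\rho(X)$ in $\Omega$ by
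\[
x_d=\rho+P_{\sigma\rho}\psi(z).
\]
Then $|h-\rho|\le\rho/2$, $2/3\le D_d\rho\le2$, and $|\partial_t^iD^j\rho|\le N_{i,j}\rho^{1-2i-j}$. We study the operator
\[
\cL u=u_t-a_{ij}(z)D_{ij}u-\rho^{-1}b_{ij}(z)D_i\rho\,D_ju .
\]
Here $a$ and $b$ are real measurable matrices, $a$ is symmetric, and for some $\kappa\in(0,1]$
\begin{equation}\label{eq:ell}
a_{ij}\xi_i\xi_j\ge\kappa|\xi|^2,\qquad (a_{ij}-b_{ij})\xi_i\xi_j\ge\kappa|\xi|^2,\qquad |a_{ij}|,|b_{ij}|\le\kappa^{-1}.
\end{equation}
Equation \eqref{eq:model} corresponds to $b=\alpha a$. The letters $N$ and $c$ denote positive constants that depend only on $d,\kappa,K$ and on their subscripts. We write $A\sim B$ if $cB\le A\le NB$.

A triple $(a,b,\psi)$ is called \emph{smooth} if $a,b$ are smooth and periodic in each variable, and all derivatives of $\psi$ of positive order are bounded. Suppose that $b=0$ or that $\psi$ is regular. For a smooth triple, every bounded continuous $U$ is the boundary value of a unique bounded solution of $\cL u=0$, and
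\begin{equation}\label{eq:poisson}
u(X)=\int_{\R^d}U\,d\omega^X
\end{equation}
with probability measures $\omega^X$; see Section \ref{sec:exist}. As is customary for non-divergence equations, measurable coefficients are handled by approximation.

\begin{defn}\label{def:pm}
A \emph{parabolic measure} of $\cL$ is a family $\{\omega^X\}_{X\in\Omega}$ such that each $\omega^X$ is the weak limit of the measures $\omega_n^X$ of one sequence of smooth triples $(a^n,b^n,P_{1/n}\psi)$. We require that $(a^n,b^n)$ satisfy \eqref{eq:ell} and converge to $(a,b)$ a.e., and that $b^n=0$ if $b=0$. The function \eqref{eq:poisson} is called the solution with data $U$.
\end{defn}

Every such sequence of triples has a subsequence along which the measures converge. If $a$ is continuous, the interior $W^{1,2}_p$ estimates show that \eqref{eq:poisson} is a strong solution. For measurable $a$ the limit may depend on the sequence \cite{Na}. Our results apply to every limit.

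\subsection{Main results}
We assume \eqref{eq:lip} and \eqref{eq:ell}. The first result is a scale invariant comparison of parabolic measure with Lebesgue measure.

\begin{thm}\label{thm:measure}
Suppose that \eqref{eq:reg} holds. There is $q=q(d,\kappa,K)\in(1,\infty)$ such that every parabolic measure of $\cL$ has the following properties.
\begin{itemize}
\item[(i)] For every $X=[z,h]\in\Omega$ and every Borel function $U$,
\[
\int|U|\,d\omega^X\le N\sup_{r\ge h}\Big(\fint_{Q_r(z)}|U|^q\Big)^{1/q}.
\]
\item[(ii)] If $\tau\in(0,1)$ and $E\subset Q_r(z)$ is a Borel set with $|E|\ge\tau|Q_r|$, then $\omega^X(E)\ge c_\tau$ for $X=[z+(4r^2,0),r]$.
\end{itemize}
\end{thm}

The second result is the solvability of the Dirichlet problem.

\begin{thm}\label{thm:solv}
In the setting of Theorem {\rm\ref{thm:measure}}, let $q<p<\infty$ and $U\in L_p(\R^d)$. Then the solution \eqref{eq:poisson} converges to $U$ non-tangentially a.e., and
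\[
\|\cN u\|_{L_p(\R^d)}\le N_p\|U\|_{L_p(\R^d)}.
\]
If $a$ is continuous, $u$ is the only solution in $W^{1,2}_{d+1,\mathrm{loc}}(\Omega)$ with $\cN u\in L_p$ and with this non-tangential limit.
\end{thm}

The last result is the converse. Here we assume that the singular term is absent.

\begin{thm}\label{thm:nec}
Let $b=0$, $1<p<\infty$, and $K_1>0$. Suppose that, for some parabolic measure of $\cL$, the solutions \eqref{eq:poisson} satisfy $\|\cN u\|_{L_p}\le K_1\|U\|_{L_p}$ for all $U\in C_0(\R^d)$. Then $\psi$ is regular, with a constant in \eqref{eq:reg} that depends only on $d,\kappa,K,p$, and $K_1$.
\end{thm}

\section{Auxiliary tools}\label{sec:aux}

From now on the triple is smooth unless we say otherwise. Condition \eqref{eq:reg} is assumed only where stated. We use freely the Aleksandrov--Krylov maximum principle and the Krylov--Safonov estimates for equations with bounded drift \cite{Kr}. Interior estimates are stated for one pair of concentric cylinders; by covering they hold for any other fixed pair.

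\subsection{Adjoint solutions}
Let $\cL_0=\partial_t-a_{ij}D_{ij}$. We call $G$ an \emph{adjoint solution} if $G_t+D_{ij}(a_{ij}G)=0$. For smooth $w$ and a test function $\varphi$, expanding $\int G\cL_0(\varphi w)=0$ gives
\begin{equation}\label{eq:id}
\int G\varphi\,\cL_0w=\int G\,(2a_{ij}D_i\varphi D_jw-w\cL_0\varphi).
\end{equation}
If $G\ge0$ and $|\cL_0u|\le N|Du|$, the choice $w=u^2$, $\varphi=\eta^2$ yields
\begin{equation}\label{eq:cacc}
\int G\eta^2|Du|^2\le N_\eta\sup_{\supp\eta}u^2\int_{\supp\eta}G .
\end{equation}
The next two lemmas are essentially due to Escauriaza \cite{Es}, after \cite{Ba,FSt} in the elliptic case. They are proved in Appendix \ref{app} in the form we need.

\begin{lem}\label{lem:m}
There is a smooth, positive, periodic adjoint solution $m=m(z)$. For all concentric balls $B_r'\subset B'_{2r}$ in $\R^{d-1}$ and all $Q=Q_r(z)$,
\begin{gather}
\int_{B'_{2r}}m(s,x')\,dx'\le N\int_{B'_r}m(t,x')\,dx'\quad\text{if }|s-t|\le4r^2,\label{eq:slice}\\
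\Big(\fint_Qm^{d/(d-1)}\Big)^{(d-1)/d}\le N\fint_Qm.\label{eq:rh}
\end{gather}
\end{lem}

We also write $m$ for the measures $m\,dz$ and $m\,dX$, and $\fint f\,dm$ for averages with respect to them. By the lemma, $m$ is a doubling $A_\infty$ weight. In particular, there is $p_0=p_0(d,\kappa)$ such that
\begin{equation}\label{eq:ainf}
\fint_Q|f|\le N\Big(\fint_Q|f|^{p_0}dm\Big)^{1/p_0},\qquad \frac{m(E)}{m(Q)}\le N\Big(\frac{|E|}{|Q|}\Big)^{1/d}\quad\text{for }E\subset Q.
\end{equation}
The same holds on cylinders.

\begin{lem}\label{lem:adj}
Let $G\ge0$ be an adjoint solution in $C_4$ and $w=G/m$. Then $\sup_{C_1(9,0)}w\le N\inf_{C_1}w$. Moreover, for some $\delta=\delta(d,\kappa)>0$, the parabolic $C^\delta$ norm of $w$ in $C_{1/2}$ is at most $N\fint_{C_4}w\,dm$.
\end{lem}

We fix $\delta=\delta(d,\kappa,K)\in(0,1)$ for which both this lemma and Lemma \ref{lem:flat} hold. The proof of the latter does not use the rest of this section.

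\subsection{Dyadic oscillation of the coefficients}
A parabolic dyadic cube $I\subset\R^d$ has spatial side $\ell(I)$ and duration $\ell(I)^2$. By the one-third trick, there are finitely many dyadic grids such that each $Q_r(z)$ lies in a cube of one of them with side at most $Nr$. Sums over $J\subset I$ run over the grid of $I$. Let $f_J$ be the Lebesgue average of $f$ over $J$, and let $\Delta_Jf=\max|f_{J'}-f_J|$, the maximum being over the children $J'$ of $J$. Put
\[
\mathcal F=\{m,\,ma_{ij},\,mb_{ij}\},\qquad e_J=\max_{F\in\mathcal F}\frac{\Delta_JF}{m_J},\qquad
\nu(I)^2=\frac1{m(I)}\sum_{J\subset I}\Big(\frac{\ell(J)}{\ell(I)}\Big)^{\delta}e_J^2\,m(J).
\]

\begin{lem}\label{lem:dy}
{\rm(i)} We have $\sum_{J\subset I}\nu(J)^2m(J)\le Nm(I)$. In particular, $\nu(I)\le N$.

{\rm(ii)} Let $g$ be bounded and supported in $I$. Suppose that
\[
\sum_{J\subset I,\ \ell(J)=r}(\Delta_Jg)^2m(J)\le B^2\big(r/\ell(I)\big)^{2\delta}m(I)
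\]
for every $r$. Then $|\int(F-F_I)g\,dz|\le NB\nu(I)m(I)$ for $F\in\mathcal F$.
\end{lem}

\begin{proof}
Part (i) is a form of the summation condition of \cite{FKP,Bu}. Each $F\in\mathcal F$ is a difference of two functions $f$ with $f\sim m$. Since $(s\log s)''=1/s$ and $f_{J'}\le Nf_J$,
\[
\sum_{J'}|J'|f_{J'}\log f_{J'}-|J|f_J\log f_J\ge c|J|(\Delta_Jf)^2/f_J .
\]
Summing over $J\subset I$, we bound the sum of the right-hand sides by $\int_If\log(f/f_I)$. By \eqref{eq:rh} this is at most $Nm(I)$. Hence $\sum_{J\subset I}e_J^2m(J)\le Nm(I)$, and (i) follows by summing a geometric series. By orthogonality of martingale differences, the integral in (ii) is at most $\sum_{J\subset I}e_J\,m(J)\Delta_Jg$. Now apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Whitney cylinders and averaged coefficients}
Cover $\Omega$ by cylinders $C^k=C_{r_k}(X_k)$, where
\[
X_k=[z_k,h_k],\qquad r_k=h_k/(100+100K),
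\]
so that the dilates $20C^k$ have bounded overlap. Here $\lambda C^k=C_{\lambda r_k}(X_k)$. The notation $f=O(B)$ in $\lambda C^k$ means that $r_k^{2i+j}|\partial_t^iD^jf|\le N_{i,j}B$ there for all $i,j\ge0$. If no set is named, it is $C^k$. We choose the cover together with a partition of unity $0\le\varphi_k\in C_0^\infty(C^k)$ such that $\varphi_k=O(1)$.

Let $Q^k=Q_{r_k}(z_k)$, and choose a dyadic cube $I_k\supset Q_{4h_k}(z_k)$ with $\ell(I_k)\le Nr_k$. Put
\begin{gather*}
\mu_k=m(Q^k),\qquad \nu_k=\nu(I_k),\qquad \beta_k=\beta(z_k,4h_k),\\
m_k=m_{I_k},\qquad a^k=(ma)_{I_k}/m_k,\qquad b^k=(mb)_{I_k}/m_k .
\end{gather*}
A nonnegative sequence $\{c_k\}$ is called \emph{Carleson} if $\sum_{Q^k\subset Q}c_k|Q^k|\le N|Q|$ for all $Q=Q_r(z)$. Since $m\in A_\infty$, the Carleson embedding theorem shows that this is equivalent to the same condition with $m$ in place of Lebesgue measure. Thus $\{\nu_k^2\}$ is Carleson by Lemma \ref{lem:dy}. So is $\{\beta_k^2\}$ if \eqref{eq:reg} holds.

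Suppose that $f$ is supported in $10C^k$ and $\sup|f|+r_k^\delta[f]_{C^\delta}\le1$. Lemma \ref{lem:dy}(ii), applied for each $x_d$, gives
\begin{equation}\label{eq:weak}
\Big|\int(F-F_{I_k})f\,dX\Big|\le N\nu_kr_k\mu_k,\qquad F\in\mathcal F .
\end{equation}
In $\Omega$ we define
\[
\bar m=P_\rho m,\qquad \bar a=P_\rho(ma)/\bar m,\qquad \bar b=P_\rho(mb)/\bar m .
\]
The pair $(\bar a,\bar b)$ satisfies \eqref{eq:ell}, and we denote the corresponding operator by $\bar\cL$. In $20C^k$ we have $\bar m\sim m_k$ by doubling, and
\begin{equation}\label{eq:slow}
\bar m/m_k-1,\ \ \bar a-a^k,\ \ \bar b-b^k=O(\nu_k),\qquad D\rho-D\rho(X_k),\ \ \rho\rho_t=O(\beta_k).
\end{equation}
Indeed, every derivative of $P_\rho(F-F_{I_k})$ is an integral of $F-F_{I_k}$ against a smooth bump supported in $I_k$, so Lemma \ref{lem:dy}(ii) applies. If $l$ is optimal in the definition of $\beta_k$, then $P_rl=l$, and therefore $\rho-(x_d-l)=-P_{\sigma\rho}(\psi-l)=O(r_k\beta_k)$.

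For $y\in\{t,x_1,\dots,x_{d-1}\}$ we write $\{f,g\}_y=D_df\,\partial_yg-\partial_yf\,D_dg$. When there are no boundary terms,
\begin{equation}\label{eq:jac}
\int S\{f,g\}_y=-\int f\{S,g\}_y .
\end{equation}

Finally, the drift of $\cL$ is bounded once $20C^k$ is rescaled to unit size. We may thus apply the Harnack inequality along a segment in the coordinates $(z,h)$. For a nonnegative solution this gives
\begin{equation}\label{eq:chain}
u([z,h])\le N_Au([\tilde z,\tilde h])\quad\text{if}\quad r/A\le h,\tilde h\le Ar,\quad\|z-\tilde z\|\le Ar,\quad\tilde t-t\ge r^2/A .
\end{equation}
By Lemma \ref{lem:adj}, the same holds for the quotients $G/m$ with time reversed.

\section{Interior estimates}\label{sec:int}

In the first three lemmas, $u$ is a smooth solution of $\cL_0u=\mathbf c\cdot Du$, $|\mathbf c|\le N$, in the closure of the largest cylinder that occurs. When $u>0$, the function $v=-\log u$ satisfies
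\begin{equation}\label{eq:v}
\cL_0v=\mathbf c\cdot Dv-a_{ij}D_ivD_jv .
\end{equation}
Since $m$ need not be an $A_2$ weight, we have no general weighted Poincar\'e inequality at hand. There is one for solutions, however. Estimates of this type, with exponent two, go back to the elliptic theory of \cite{EK}.

\begin{lem}\label{lem:poin}
We have $\osc_{C_1}u\le N\fint_{C_2}|Du|\,dm$.
\end{lem}

\begin{proof}
We first show that, for solutions in $C_5$ and every $\varepsilon\in(0,1)$,
\begin{equation}\label{eq:eps}
\osc_{C_1}u\le N\varepsilon\osc_{C_5}u+N_\varepsilon\fint_{C_5}|Du|\,dm .
\end{equation}
We may assume that $\inf u=0$ and $\sup u=1$. Choose $r=r_\varepsilon\in(0,1)$ so that $\osc_{C_{2r}(Y)}u\le\varepsilon$ for all $Y=(s,y)\in\overline{C_1}$. Take a smooth function $g\ge0$ with $g'>0$, $g(2)\le\varepsilon$, and $g(3)\ge1$. In the region $(s-r^2,s)\times\{r<|x-y|<3\}$, let
\[
\Phi=u(Y)+\varepsilon+g(|x-y|)+(s-t)/r^2 .
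\]
Then $u\le\Phi$ on the parabolic boundary of the region. Since $|D\Phi|\ge c_\varepsilon$,
\[
(\cL_0-\mathbf c\cdot D)(u-\Phi)\le N_\varepsilon\min(|D\Phi|,1)\le N_\varepsilon|D(u-\Phi)|+N_\varepsilon\min(|Du|,1).
\]
We treat the first term on the right as a drift and apply the Aleksandrov--Krylov estimate. Together with \eqref{eq:ainf}, it gives for $|s|\le1$
\[
\osc_{|x|\le1}u(s,x)\le\varepsilon':=2\varepsilon+N_\varepsilon\Big(\fint_{C_5}|Du|\,dm\Big)^{1/(p_0(d+1))}.
\]
The functions $\pm u-2\varepsilon'|x|^2-N\varepsilon't$ are strict subsolutions in $C_1$. At each time they are larger at $x=0$ than on $|x|=1$, so their maxima are attained at $t=-1$. Hence $\osc_{C_1}u\le N\varepsilon'$, and \eqref{eq:eps} follows from Young's inequality.

Now let $u$ be a solution in $C_2$ and $B=\fint_{C_2}|Du|\,dm$. By doubling, there is $n>0$ such that $\fint_{C_r(Y)}|Du|\,dm\le Nr^{-n}B$ whenever $C_r(Y)\subset C_2$. Put
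\[
S=\sup\{r^n\osc_{C_r(X)}u:C_{2r}(X)\subset C_2\}.
\]
Cover $C_r(X)$ by boundedly many cylinders $C_{r/10}(Y)$ with $Y\in C_r(X)$, and apply the rescaled \eqref{eq:eps} to each. We get $S\le N\varepsilon S+N_\varepsilon B$. For small $\varepsilon$ this gives $S\le NB$.
\end{proof}

The next lemma concerns $v$, whose oscillation is not bounded a priori. Let $\Psi(s)=\min(s,s^2)$.

\begin{lem}\label{lem:log}
If $u>0$, then
\[
\fint_{C_1}|Dv|^2dm\le N(1+\osc_{C_2}v),\qquad \Psi\big(\osc_{C_1}v\big)\le N\fint_{C_2}|Dv|^2dm .
\]
\end{lem}

\begin{proof}
The first estimate follows from \eqref{eq:v} and \eqref{eq:id} with $w=v-\inf v$ and $\varphi=\eta^2$.

For the second, suppose first that $u$ is a solution in $C_5$, and normalize $m(C_1)=1$. Let $v^+(t)$ and $v^-(t)$ be the maximum and minimum of $v(t,\cdot)$ on $\{|x|\le2\}$. For $\varepsilon\in(0,1)$ and $|t|\le2$, the Harnack inequality gives $v^+(t)\le v^-(t-\varepsilon)+N_\varepsilon$. Hence
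\[
\int_{-2}^2(v^+-v^-)\,dt\le\varepsilon\osc_{C_5}v+N_\varepsilon .
\]
Let $\eta(x)\ge0$ be a cut-off function supported in $\{|x|<2\}$ and equal to one on $\{|x|<1\}$. Put $V(t)=\int m\eta v\,dx/\int m\eta\,dx$. The adjoint equation gives
\[
V'\int m\eta\,dx=\int m\big(\eta\cL_0v-2a_{ij}D_i\eta D_jv-(v-V)a_{ij}D_{ij}\eta\big)\,dx,
\]
and $\int m\eta\,dx\sim1$ by \eqref{eq:slice}. By the Harnack inequality again, $V(2)-N\le v\le V(-2)+N$ in $C_1$. Therefore
\[
\osc_{C_1}v\le N+\int_{-2}^2|V'|\,dt\le N\varepsilon\osc_{C_5}v+N_\varepsilon\Big(1+\fint_{C_5}|Dv|^2dm\Big).
\]
For a solution in $C_2$, put $e=\fint_{C_2}|Dv|^2dm$. The absorption argument of Lemma \ref{lem:poin} now gives $\osc_{C_{3/2}}v\le N(1+e)$, which settles the case $e\ge1$. If $e\le1$, then $u$ is comparable to a constant in $C_{3/2}$, and Lemma \ref{lem:poin} gives $\osc_{C_1}v\le Ne^{1/2}$.
\end{proof}

We measure the distance from a function $f$ to affine functions by
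\[
E_f(X,r)=r^{-1}\inf_{l\text{ affine}}\ \sup_{C_r(X)}|f-l|.
\]

\begin{lem}\label{lem:flat}
There is $\delta>0$ with the following property. If $u>0$ and $o:=\osc_{C_4}v\le A$, then for $0<r\le1/2$,
\[
\sup_{X\in C_2}\osc_{C_r(X)}v\le N_Ar^\delta o,\qquad \fint_{C_2}E_v(X,r)^2\,dm\le N_Ar^{2\delta}o^2 .
\]
\end{lem}

\begin{proof}
Normalize $\inf u=1$, so that $o':=\osc_{C_4}u\le N_Ao$. The first assertion is then the Krylov--Safonov estimate.

By \eqref{eq:cacc} and Lemma \ref{lem:poin}, whenever $C_{4r}(X)\subset C_4$,
\[
\Big(\fint_{C_r(X)}|Du|^2dm\Big)^{1/2}\le N\fint_{C_{4r}(X)}|Du|\,dm .
\]
For a doubling measure, such an inequality remains true locally with some exponent $p_1>2$ on the left. This is Gehring's lemma; see \cite{ZG}. Thus $\fint_{C_3}|Du|^{p_1}dm\le N(o')^{p_1}$. Put $M_r(X)=r^{-1}\osc_{C_r(X)}u$, so that $E_u(X,r)\le M_r(X)$. Lemma \ref{lem:poin}, Jensen's inequality, and doubling give
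\begin{equation}\label{eq:meyers}
\fint_{C_2}M_r^{p_1}\,dm\le N(o')^{p_1}.
\end{equation}

Next we use the parabolic $W^{2,\varepsilon}$ estimate, which originates with F.-H.~Lin and L.~Wang; see \cite[Proposition 3.1]{Da}. It gives $\varepsilon>0$ such that the following holds for every $\lambda\ge1$. For each $(t_0,x_0)\in C_3$ outside a set of measure at most $N\lambda^{-\varepsilon}$, there is an affine $l$ with
\[
|u-l|\le\lambda o'\big(|x-x_0|^2+t_0-t\big)\quad\text{in }C_c(t_0,x_0)\cap\{t\le t_0\}.
\]
The cited result has no drift. To remove ours, note that $\tilde u(t,x,y)=y\,(u(t,x)-1)$, $1<y<2$, solves
\[
\tilde u_t=a_{ij}D_{ij}\tilde u+y\,\mathbf c_jD_jD_y\tilde u+ND_{yy}\tilde u .
\]
This equation is uniformly parabolic for large $N$, and we conclude by covering and Fubini's theorem.

Take $\lambda=r^{-1/2}$ and $(t_0,x_0)=X+(r^2,0)$. By \eqref{eq:ainf}, for small $r$ we have $E_u(X,r)\le3r^{1/2}o'$ outside a subset of $C_2$ of relative $m$-measure at most $Nr^{\varepsilon/2d}$. On that subset we use H\"older's inequality and \eqref{eq:meyers}. This proves the second assertion for $E_u$; for $r\ge c$ it follows from \eqref{eq:meyers} alone. Finally, Taylor's formula for the logarithm gives $E_v\le E_u+M_r\osc_{C_r(X)}u$. The last term is controlled by \eqref{eq:meyers} and the H\"older estimate.
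\end{proof}

We can now pair the weak error in the coefficients with $v$ and $Dv$.

\begin{lem}\label{lem:pair}
Let $u>0$ solve $\cL u=0$ in $20C^k$, and put $v=-\log u$ and $o_k=\osc_{4C^k}v$. Let $F\in\mathcal F$ and $f\in C_0^\infty(C^k)$ with $f=O(1)$. Then
\[
\Big|\int(F-F_{I_k})fDv\Big|+\frac1{r_k}\Big|\int(F-F_{I_k})f\,(v-v(X_k))\Big|\le
\begin{cases}N_A\mu_k\nu_ko_k&\text{if }o_k\le A,\\ N\mu_ko_k&\text{if }o_k\ge1.\end{cases}
\]
\end{lem}

\begin{proof}
Rescale so that $C^k=C_1$. Suppose first that $o_k\ge1$. We estimate $\int FfDv$ by the first inequality of Lemma \ref{lem:log}, and $\int F_{I_k}fDv$ by integrating by parts. The bound for the second integral is immediate.

Now let $o_k\le A$. The second integral is covered by \eqref{eq:weak} and Lemma \ref{lem:flat}. For the first, we apply Lemma \ref{lem:dy}(ii) to $g(z)=\int fD_jv\,dx_d$. Let $J\subset I_k$ have side $r$. If $r>1/(2d)$, integration by parts gives $\Delta_Jg\le No_k$.

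If $r\le1/(2d)$, cut the $x_d$-axis into intervals $H$ of length $r$. Suppose that $J\times H$ meets $C_1$, let $X$ be any point of this box, and let $l$ be optimal for $E_v(X,dr)$. Write $fD_jv=fD_j(v-l)+fD_jl$. Integrating by parts in $x_j$, we see that the averages of the first summand over $J\times H$ and over each $J'\times H$ are at most $NE_v(X,dr)$ in absolute value. The oscillation of the second summand on $J\times H$ is at most $Nr|Dl|\le N\osc_{C_{dr}(X)}v$. Summing over $H$ and $J$, we get
\[
\sum_{\ell(J)=r}(\Delta_Jg)^2m(J)\le N\int_{C_2}\Big(E_v(X,dr)+\osc_{C_{dr}(X)}v\Big)^2dm\le N_Ar^{2\delta}o_k^2\mu_k
\]
by Lemma \ref{lem:flat}. This is the hypothesis of Lemma \ref{lem:dy}(ii).
\end{proof}

\section{Proofs of main results: solvability}\label{sec:suff}

\subsection{A lower bound for solutions}
We begin with a qualitative remark. For a smooth triple, $\rho_t$ and $D^2\rho$ are bounded near $\partial\Omega$. Hence, for small $\gamma>0$ and small $\rho$,
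\[
\cL\rho^\gamma=\gamma\rho^{\gamma-2}\big[(a_{ij}-b_{ij}-\gamma a_{ij})D_i\rho D_j\rho+\rho\cL_0\rho\big]\ge c\gamma\rho^{\gamma-2}.
\]
It follows that $\rho^\gamma+|z-z_0|^2$ is a local barrier at $[z_0,0]$. The Dirichlet problem in $T_r(z)$ is therefore solvable by Perron's method. If a solution has Lipschitz values $U$ on $\partial\Omega$, the barrier and the Schauder estimates give, locally,
\begin{equation}\label{eq:qual}
|u-U|+\rho|Du|+\rho^2(|D^2u|+|u_t|)\le N_*\rho^{\gamma/2},
\end{equation}
where $N_*$ depends on the smoothness. We use \eqref{eq:qual} only to ensure that integrals converge and that boundary terms vanish.

\begin{proposition}\label{prop:low}
Suppose that \eqref{eq:reg} holds. Let $0\le u\le1$ solve $\cL u=0$ in $T_{10r}(z)$ and be continuous up to $\partial\Omega$, with Lipschitz boundary values. Suppose that these values equal one on a subset of $Q_r(z)$ of measure at least $\tau|Q_r|$. Then $u([z+(4r^2,0),r])\ge c_\tau$.
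\end{proposition}

\begin{proof}
Let $R\ge10$ and $\Lambda\ge1$ be parameters, to be chosen at the end. By translation and scaling, we may take $z=0$ and $r=R$. Put
\[
v=-\log\big(e^{-\Lambda}+(1-e^{-\Lambda})u\big),\qquad\text{so that}\quad 0\le v\le\Lambda,\quad \cL v=-a_{ij}D_ivD_jv .
\]
Let $\xi=\zeta(z)\chi(\rho)$. Here $\zeta\in C_0^\infty(Q_{R+1})$ takes values in $[0,1]$, equals one on $Q_R$, and has derivatives bounded independently of $R$. The function $\chi$ is smooth and nonincreasing, equal to one on $[0,1]$ and to zero on $[2,\infty)$. Let $\cK$ be the set of $k$ for which $C^k$ meets $\supp\xi$. Define
\[
\cE=\int\xi\rho|Dv|^2\,dm,\qquad o_k=\osc_{4C^k}v,\qquad w_k=\xi(X_k)+r_k,\qquad\theta_k=w_k(\nu_k+\beta_k)+r_k .
\]
For $k\in\cK$ we have $\xi-\xi(X_k)=O(r_k)$ and $\theta_k\le Nw_k\le N$. We call a quantity \emph{negligible} if, for every $A\ge1$, its absolute value is at most
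\begin{equation}\label{eq:negl}
N_A\sum_{k\in\cK,\ o_k\le A}\mu_k\theta_ko_k+N\sum_{k\in\cK,\ o_k>A}\mu_kw_ko_k .
\end{equation}
The sign $\simeq$ denotes equality up to a negligible quantity.

\smallskip
\emph{Step 1: the energy inequality.} Suppose that $Z$ is supported in $\supp\xi$ and $Z=O(m_k\theta_k)$ for all $k\in\cK$. Then
\begin{equation}\label{eq:smoothneg}
\int Z\,Dv\simeq0,\qquad\int Z\rho\,D^2v\simeq0,\qquad\int Z\rho\,v_t\simeq0 .
\end{equation}
To see this, insert $\varphi_k$, replace $v$ by $v-v(X_k)$, and move all derivatives off $v$.

Define
\[
H=\frac{D_d\rho}{(\bar a_{ij}-\bar b_{ij})D_i\rho D_j\rho},\qquad \Phi=\xi\rho H .
\]
By \eqref{eq:ell} and \eqref{eq:slow}, we have $H\sim1$ and $H-H(X_k)=O(\nu_k+\beta_k)$. We claim that
\begin{equation}\label{eq:avg}
c\,\cE\le-\int m\Phi\,\cL v\simeq-\int\bar m\Phi\,\bar\cL v .
\end{equation}
The inequality follows from the equation for $v$. For the rest, let $\Phi_k=\varphi_k\Phi=O(r_kw_k)$ and $F^k=ma-m_ka^k$. Identity \eqref{eq:id} holds for the pair $(m,a)$ and also for the constant pair $(m_k,a^k)$. Subtracting the two, we obtain
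\begin{multline*}
\int\Phi_k\big[(m-m_k)v_t-F^k_{ij}D_{ij}v\big]\\
=2\int F^k_{ij}D_i\Phi_kD_jv-\int(v-v(X_k))\big[(m-m_k)\partial_t\Phi_k-F^k_{ij}D_{ij}\Phi_k\big].
\end{multline*}
By Lemma \ref{lem:pair}, the sum of these expressions over $k$ is negligible. The same lemma applies to the drift terms $\int\Phi_k\rho^{-1}(mb_{ij}-m_kb^k_{ij})D_i\rho D_jv$. Finally, by \eqref{eq:slow} and the proof of \eqref{eq:smoothneg}, we may replace $m_k,a^k,b^k$ by $\bar m,\bar a,\bar b$ in the $k$th term. This proves \eqref{eq:avg}.

Integrate by parts once in the second-order term of $\bar\cL$. By \eqref{eq:slow} and \eqref{eq:smoothneg}, the result is negligible unless the derivative falls on $\rho$. Thus
\[
-\int\bar m\Phi\,\bar\cL v\simeq-\int\xi\bar m\,V\cdot Dv-\int\xi\bar mH\rho\,v_t,\qquad V_j=H(\bar a_{ij}-\bar b_{ij})D_i\rho .
\]
By the choice of $H$, we have $V\cdot D\rho=D_d\rho$. Consequently,
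\[
V\cdot Dv=D_dv+\sum_{j<d}\frac{V_j}{D_d\rho}\{\rho,v\}_{x_j},\qquad
\rho v_t=\frac{1}{D_d\rho}\Big(\tfrac12\{\rho^2,v\}_t+\rho\rho_tD_dv\Big).
\]
Apply \eqref{eq:jac} to the brackets, with $S=\xi\bar mV_j/D_d\rho$ or $S=\xi\bar mH/D_d\rho$. In both cases $\rho DS$, $\rho^2S_t$, and $S\rho\rho_t$ are $O(m_k\theta_k)$. So by \eqref{eq:smoothneg} only the term $-\int\xi\bar mD_dv$ remains. In it we may replace $\bar m$ by $m$, using Lemma \ref{lem:pair} and \eqref{eq:slow} as before. Since $m$ does not depend on $x_d$, integration by parts in $x_d$ now gives
\begin{equation}\label{eq:energy}
c\,\cE+\int v\,|D_d\xi|\,dm\le\int_{\R^d}\zeta\,v([z,0])\,dm+\text{a negligible quantity}.
\end{equation}

\smallskip
\emph{Step 2: the estimate of \eqref{eq:negl}.} The function $\xi$ is Lipschitz in the parabolic metric, and $\Psi(o_l)\le\Lambda$. So Lemma \ref{lem:log} gives, whenever $20C^l\subset T_{10R}$,
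\begin{equation}\label{eq:oe}
w_l\mu_l\Psi(o_l)\le N\int_{8C^l}\xi\rho|Dv|^2dm+N\Lambda r_l\mu_l .
\end{equation}
We also have
\[
\sum_{\cK}r_k\mu_k+\sum_{\cK}(\nu_k+\beta_k)^2\mu_k\le Nm(Q_R),
\]
and $o_k^2\le A\Psi(o_k)$ if $o_k\le A$. By Young's inequality, the first term of \eqref{eq:negl} is therefore at most
\[
R^{-1}\big(\cE+\Lambda m(Q_R)\big)+N_{A,R}\,m(Q_R).
\]

We turn to the cylinders with $o_k>A$, which we call \emph{steep}. To each steep $k\in\cK$ assign an index $l=\pi(k)$ with $[z_k,Rh_k]\in C^l$. Then $r_l\sim Rr_k$, $z_k\in Q^l$, $w_k\le Nw_l$, and $20C^l\subset T_{10R}$. Fix such an $l$, and cut $Q^l$ into time slabs of duration $(r_l/R)^2$. By \eqref{eq:slice}, the indices $k\in\pi^{-1}(l)$ with $z_k$ in a given slab satisfy $\sum\mu_k\le NR^{-2}\mu_l$.

From each slab select one such index with the largest $o_k$. Split the selected indices into boundedly many families, so that within a family the cylinders $4C^k$ are separated in time by at least $(r_l/R)^2$. Order one nonempty family in time, and let $v_i^+$ and $v_i^-$, $1\le i\le n$, be the supremum and infimum of $v$ on its cylinders $4C^k$. Put $X_l^\pm=X_l\pm(9r_l^2,0)\in4C^l$. By \eqref{eq:chain},
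\[
v_1^+\le v(X_l^-)+N_R,\qquad v_{i+1}^+\le v_i^-+N_R,\qquad v(X_l^+)\le v_n^-+N_R .
\]
Adding these inequalities, we get $\sum_i(v_i^+-v_i^-)\le o_l+2nN_R$. We now fix $A=4N_R+2$. Each summand exceeds $A$, so the sum is at most $2o_l$, and $o_l\ge1$. It follows that
\[
\sum_{\pi(k)=l}\mu_kw_ko_k\le NR^{-2}w_l\mu_l\Psi(o_l).
\]
The indices $l$ that occur satisfy $\sum r_l\mu_l\le NR\,m(Q_R)$. By \eqref{eq:oe}, the second term of \eqref{eq:negl} is thus at most $NR^{-1}(\cE+\Lambda m(Q_R))$.

\smallskip
\emph{Step 3: conclusion.} By \eqref{eq:qual}, $\cE$ is finite. For large $R$ we can therefore absorb the term $NR^{-1}\cE$ into the left-hand side of \eqref{eq:energy}. Note that $\int|D_d\xi|\,dm=\int\zeta\,dm\sim m(Q_R)$. By the hypothesis and \eqref{eq:ainf}, the boundary integral in \eqref{eq:energy} is at most $(1-\tau')\Lambda\int\zeta\,dm$, where $\tau'=c\tau^{p_0}$. Hence there is a point $Y\in\supp D_d\xi$ with
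\[
v(Y)\le(1-\tau'+N/R)\Lambda+N_R .
\]
Choose $R$ so that $N/R\le\tau'/2$, and then $\Lambda$ so large that the right-hand side is at most $\Lambda-1$. Then $u(Y)\ge e^{-\Lambda}$. Since $1\le\rho(Y)\le2$ and $Y$ lies over $Q_{R+1}$, the proposition follows from \eqref{eq:chain}.
\end{proof}

\subsection{Existence of parabolic measure}\label{sec:exist}
Suppose that $b=0$ or that \eqref{eq:reg} holds. Let $0\le u\le1$ be a solution in $T_r(z)$ that vanishes continuously on $\partial\Omega$. We claim that $u\le N(s/r)^c$ in $T_s(z)$. Under \eqref{eq:reg}, Proposition \ref{prop:low} applies to $1-u$ at every point of $T_{r/20}(z)$. It gives $u\le1-c$ there, and we iterate. If $b=0$, the claim is the Krylov--Safonov boundary estimate, because the complement of $\Omega$ fills a fixed fraction of every backward cylinder centered on $\partial\Omega$.

Apply the claim to a solution in $T_r(z)$ whose data vanish on $Q_{r/2}(z)$ and equal one on the part of the parabolic boundary that lies in $\Omega$. As $r\to\infty$, these solutions tend to zero locally uniformly. Hence the comparison principle holds for bounded solutions in every open subset of $\Omega$. Exhausting $\Omega$ by the sets $T_r$, we obtain \eqref{eq:poisson} and the estimate
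\begin{equation}\label{eq:decay}
\omega^{[z,h]}\big(\R^d\setminus Q_r(z)\big)\le N(h/r)^c .
\end{equation}

For a general triple, periodization and mollification produce a sequence as in Definition \ref{def:pm}. Conditions \eqref{eq:lip} and \eqref{eq:reg} are convex and translation invariant, so $P_{1/n}\psi$ inherits them. By \eqref{eq:decay} and the interior H\"older estimate, along a subsequence the solutions converge locally uniformly for every bounded continuous $U$. The limit is a parabolic measure, and it satisfies \eqref{eq:chain} and \eqref{eq:decay}. In particular, continuous data are attained continuously.

\subsection{Estimates in $L_p$}

\begin{proof}[Proof of Theorem {\rm\ref{thm:measure}}]
It is enough to prove (i) for $U\in C_0(\R^d)$ and (ii) for compact $E$. These statements pass to weak limits, so we may assume that the triple is smooth. Part (ii) follows from Proposition \ref{prop:low} with Lipschitz data decreasing to $1_E$. In particular, there is $c_0>0$ such that for open sets $\mathcal O$,
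\begin{equation}\label{eq:bl}
|\mathcal O\cap Q_{3h}(z)|\le|Q_h|/2\quad\Longrightarrow\quad\omega^{[z,h]}(\mathcal O)\le1-c_0 .
\end{equation}

To prove (i), first let $0\le U\le1$, and let $u$ be the solution with data $U$. Put
\[
\mathcal D([z,h])=\sup_{r>h}\fint_{Q_r(z)}U,\qquad f(\lambda)=\sup\{u(X):X\in\Omega,\ \mathcal D(X)\le\lambda\}.
\]
The function $\mathcal D$ is continuous in $\overline\Omega$, and $\mathcal D\ge U$ on $\partial\Omega$. By \eqref{eq:decay}, we can fix $A$ so that $\omega^{[z,h]}(Q_{Ah}(z))\ge1-c_0/2$. Given $\lambda>0$, let $\mathcal O$ be the union of the sets $Q_{Ah}(z)$ over all $[z,h]\in\Omega$ at which $\mathcal D\ge\lambda$. The comparison principle in $\{\mathcal D<\lambda\}$ gives
\[
u(X)\le\lambda+f(\lambda)\frac{\omega^X(\mathcal O)}{1-c_0/2}\qquad\text{whenever }\mathcal D(X)<\lambda .
\]
Suppose that $\mathcal D([z,h])\le\eta\lambda$. Every point of $\mathcal O\cap Q_{3h}(z)$ is the center of a ball on which the average of $U$ is at least $c\lambda$. If $\eta$ is small, the radius of this ball must be at most $h$. The weak type $(1,1)$ inequality for $U1_{Q_{4h}(z)}$ then shows that $|\mathcal O\cap Q_{3h}(z)|\le N\eta|Q_h|$. So \eqref{eq:bl} applies for a fixed small $\eta$, and we obtain
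\[
f(\eta\lambda)\le\lambda+(1-c_0/2)f(\lambda).
\]
Since $f\le1$, iteration gives $u\le N\mathcal D^\theta$ for some $\theta\in(0,1)$.

Now let $q=2/\theta$, let $U\in C_0(\R^d)$ be arbitrary, and let $B$ be the supremum in (i). The last estimate, applied to $\min(1,|U/s|^q)$, gives $\omega^X(\{|U|>s\})\le N(B/s)^2$. Integrating in $s$ proves (i).
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:solv}}]
Theorem \ref{thm:measure}(i) gives $\cN u\le N(\mathcal M|U|^q)^{1/q}$, where $\mathcal M$ is the parabolic Hardy--Littlewood maximal operator. This proves the estimate. Non-tangential convergence follows from the density of $C_0(\R^d)$ in $L_p$.

For uniqueness, let $a$ be continuous, and let $\tilde u$ be a strong solution with $\cN\tilde u\in L_p$ and non-tangential limit zero. Let $g_\varepsilon$ be its maximal function over the cones truncated to $h\le\varepsilon$. Then $g_\varepsilon\to0$ in $L_p$ by dominated convergence. By Theorem \ref{thm:measure}(ii) and \eqref{eq:chain}, we have $\omega^{[z,\varepsilon]}(Q_\varepsilon(z))\ge c$. Hence
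\[
|\tilde u(X)|\le N\int g_\varepsilon\,d\omega^X\qquad\text{if }h(X)=\varepsilon .
\]
Since $|\tilde u([z,h])|^p\le\fint_{Q_h(z)}(\cN\tilde u)^p$, the function $\tilde u$ tends to zero at infinity in $\{h\ge\varepsilon\}$. By the maximum principle, the inequality holds in all of this set. Letting $\varepsilon\to0$, we get $\tilde u=0$.
\end{proof}

\section{Proofs of main results: regularity of the boundary}\label{sec:nec}

In this section we prove Theorem \ref{thm:nec}. Thus $b=0$, and the constants may also depend on $p$ and $K_1$.

\subsection{Reduction to a sawtooth region}
It suffices to find a set $E\subset Q_1$ with
\begin{equation}\label{eq:goal}
|E|\ge c,\qquad\int_E\int_0^1\beta(z,r)^2\,\frac{dr}{r}\,dz\le N .
\end{equation}
Indeed, by scaling, every $Q_r(z_0)$ then has a subset of measure at least $c|Q_r|$ on which $\int_0^r\beta(\cdot,s)^2ds/s\le N$. Since $\beta\le K$ and $\beta(z,s)\le N\beta(\tilde z,2s)$ for $\tilde z\in Q_s(z)$, this implies \eqref{eq:reg} by the John--Nirenberg lemma for Carleson measures \cite[Lemma IV.1.12]{DS}.

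By \eqref{eq:decay}, we can fix $h_0\sim1$ so that $\omega=\omega^{X_0}$, with $X_0=[0,h_0]$, satisfies $\omega(Q_1)\ge1/2$. Since $|u(X_0)|\le\cN u$ on $Q_{h_0}$, the hypothesis gives $\omega(Z)\le N|Z|^{1/p}$ for all Borel sets $Z$. Hence $\omega(\{\mathcal M\omega>\lambda\})\le N\lambda^{-1/p}$. In one dyadic grid, consider the cubes $I$ of side at most one that meet $Q_1$ and satisfy $\omega(I)<|I|/\lambda$. Their union has $\omega$-measure at most $N/\lambda$. Removing these two sets for a large $\lambda$, we find a compact $E\subset Q_1$ with $\omega(E)\ge1/4$, hence $|E|\ge c$, such that
\begin{equation}\label{eq:dens}
\omega(Q_r(z))\sim|Q_r|\qquad\text{for }z\in E,\ 0<r\le1 .
\end{equation}

Fix a small $r_0>0$. For all large $n$, the measure $\omega_n^{X_0}$ of the approximating triple satisfies \eqref{eq:dens} for $r_0\le r\le1$. We shall prove \eqref{eq:goal} for such a smooth triple, with the inner integral restricted to $r\ge r_0$. Letting $n\to\infty$ and then $r_0\to0$ completes the proof. From now on we drop the index $n$.

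Using the parabolic distance, define
\[
s(z)=r_0+\operatorname{dist}(z,E),\qquad\cS=\{[z,h]:s(z)\le h\le h_0/10\}.
\]
Now let $\cK$ be the finite set of $k$ for which $C^k$ meets $\cS$. What we must prove is
\begin{equation}\label{eq:goal2}
\sum_{k\in\cK}\beta_k^2|Q^k|\le N .
\end{equation}
For $k\in\cK$ we have $s\le N_Ar_k$ on $Q_{Ar_k}(z_k)$. Summing a geometric series for each $z$, we get
\begin{equation}\label{eq:por}
\sum_{k\in\cK}\int_{Q_{Ar_k}(z_k)}(s/r_k)^2\,dz\le N_A .
\end{equation}

Call $l$ a \emph{neighbor} of $k$ if $C^l$ meets $4C^k$. Let $\nu_k^*$ be the sum of $\nu_l$ over the neighbors of $k$. The sequence $\{(\nu^*_k)^2\}$ is Carleson. Let $A$ be a large constant, to be fixed below. We call $k\in\cK$ \emph{good} if
\[
r_k<1/A,\qquad\nu_k^*<1/A,\qquad s<r_k/A\ \text{ on }Q_{Ar_k}(z_k).
\]
For large $A$ this implies $20C^k\subset\cS$. We call $k$ \emph{inner} if all its neighbors are good. Since $s$ is Lipschitz, \eqref{eq:por} and the Carleson property give
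\begin{equation}\label{eq:bad}
\sum_{k\in\cK\text{ not inner}}|Q^k|\le N_A .
\end{equation}

\subsection{A smooth substitute for the Green function}
Let $G\ge0$ be the Green function with pole $X_0$. It is an adjoint solution in $\Omega\setminus\{X_0\}$, and $\int\varphi\,d\omega=-\int_\Omega G\cL\varphi$ for $\varphi\in C_0^\infty(\R^{d+1}\setminus\{X_0\})$. For some constant $N_1$ we have
\begin{equation}\label{eq:green}
\int_{T_r(z)}G\le Nr^2\omega(Q_{N_1r}(z)),\qquad r^2\omega(Q_r(z))\le N\int_{T_{N_1r}(z)}G,
\end{equation}
where the second inequality requires $N_1r<h_0/2$. It follows by taking a cut-off function for $\varphi$. For the first, note that the Green potential of $1_{T_r(z)}$ is at most $2r^2$. By \eqref{eq:decay}, $\omega^X(Q_{N_1r}(z))\ge1/2$ for $X\in T_r(z)$, and the comparison principle applies.

We write $f=O_w(B)$ in $\lambda C^k$ if $|\int f\varphi|\le NB|C^k|$ for all $\varphi\in C_0^\infty(\lambda C^k)$ whose $C^3$ norm, after rescaling $C^k$ to $C_1$, is at most one.

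\begin{lem}\label{lem:W}
There is a smooth function $W$ on $\bigcup_{\cK}4C^k$ with the following properties. For each $k\in\cK$ there is a solution $g_k$ of $\partial_tg_k+a^k_{ij}D_{ij}g_k=0$ such that, in $4C^k$,
\begin{equation}\label{eq:W}
g_k=O(r_k),\qquad W-g_k=O(r_k\nu_k^*),\qquad W-G,\ \ G(a-\bar a)=O_w(r_k\nu_k^*).
\end{equation}
If $A$ is large, then $W\ge cr_k$ in $C^k$ for every good $k$.
\end{lem}

\begin{proof}
Let $k$ belong to $\cK$ or be a neighbor of an index in $\cK$. By \eqref{eq:dens} and \eqref{eq:green}, the average of $G$ over $20C^k$ is at most $Nr_k$. Lemma \ref{lem:adj} shows that $w=G/m$ satisfies $\sup w+r_k^\delta[w]_{C^\delta}\le Nr_k/m_k$ in $10C^k$. Observe that
\[
G(a-a^k)=w\big[(ma-m_ka^k)-a^k(m-m_k)\big],\qquad G-m_kw=w(m-m_k).
\]
By \eqref{eq:weak}, both expressions are $O_w(r_k\nu_k)$ in $10C^k$, and only the $C^1$ norm of the test function is needed. With \eqref{eq:slow}, this gives the assertion about $G(a-\bar a)$.

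Let $\eta=O(1)$ be supported in $10C^k$ and equal to one in $9C^k$. Let $f_k$ be the convolution of $-D_{ij}(\eta G(a_{ij}-a^k_{ij}))$ with the fundamental solution of $\partial_t+a^k_{ij}D_{ij}$. The fundamental solution is locally integrable, so moving $D_{ij}$ onto the test function shows that $f_k=O_w(r_k\nu_k)$ in $9C^k$. The function $g_k=G-f_k$ solves the constant coefficient equation in $9C^k$. By the interior estimates for distributional solutions, $g_k=O(r_k)$ in $8C^k$.

Let $l$ be a neighbor of $k\in\cK$. Then $2C^l\subset8C^k$, and $|a^k-a^l|\le N\nu_k^*$ by \eqref{eq:slow}. In $2C^l$,
\[
g_l-g_k=O_w(r_k\nu_k^*),\qquad(\partial_t+a^k_{ij}D_{ij})(g_l-g_k)=(a^k_{ij}-a^l_{ij})D_{ij}g_l=O(\nu_k^*/r_k).
\]
The same interior estimates give $g_l-g_k=O(r_k\nu_k^*)$ in $C^l$. Thus $W=\sum_l\varphi_lg_l$ satisfies \eqref{eq:W}.

Finally, let $k$ be good, and put $M=2N_1+30$. For large $A$ there is $\tilde z\in E$ within distance $r_k$ of $z_k+(M^2r_k^2,0)$. By \eqref{eq:dens} and \eqref{eq:green}, the integral of $G$ over $T=T_{N_1r_k}(\tilde z)$ is at least $cr_k^2|Q^k|$. Covering by sets $T_{\varepsilon r_k}(z)$ and using \eqref{eq:green} again, we see that $T\cap\{h<\varepsilon r_k\}$ contributes at most $N\varepsilon^2r_k^2|Q^k|$. Hence $m_kw\ge cr_k$ at some point of $T$ of height at least $cr_k$. This point is later than $20C^k$, so the adjoint form of \eqref{eq:chain} gives $m_kw\ge cr_k$ in $4C^k$, with $c$ independent of $A$. Now $W-m_kw=O_w(r_k/A)$ and $W=O(r_k)$ in $4C^k$. Testing with a mollifier of radius $\varepsilon r_k$, we get $W\ge(c-N\varepsilon-N_\varepsilon/A)r_k$ in $C^k$. Choose $\varepsilon$ small and then $A$ large.
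\end{proof}

We now regard $A$ as a fixed large constant. Define
\[
\gamma_k=r_k\Big(\fint_{3C^k}|D^2W|^2\Big)^{1/2}\ \text{ for inner }k,\qquad\gamma_k=1\ \text{ for the other }k\in\cK,
\]
and put $\tau_k=\gamma_k+\nu_k^*+\beta_k$. Interior estimates for $D^2g_k$, the equation for $g_k$, and \eqref{eq:W} give
\begin{equation}\label{eq:Wslow}
D^2W,\ W_t=O\big((\gamma_k+\nu_k^*)/r_k\big),\qquad W_t+\bar a_{ij}D_{ij}W=O(\nu_k^*/r_k).
\end{equation}

\subsection{The square function estimate}

\begin{lem}\label{lem:sq}
We have $\sum_{\cK}\gamma_k^2|Q^k|\le N+N\sum_{\cK}\nu_k^*\tau_k|Q^k|$.
\end{lem}

\begin{proof}
In this proof, $\simeq$ means equality up to an error bounded by the right-hand side above. Let $\xi$ be the sum of $\varphi_k$ over the good $k$. We may discard any integrand that is $O(\nu_k^*\tau_k/r_k)$. By \eqref{eq:bad}, we may also discard any integrand that is $O(1/r_k)$ and contains a derivative of $\xi$.

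Call $S$ \emph{slow} if $S=O(1)$ and $S-S(X_k)=O(\tau_k)$ for all $k\in\cK$. The function $\xi$, the entries of $\bar a$, $DW$, and $D\rho$, and $1/D_d\rho$ are slow, and so are products of slow functions. We claim that, for slow $S$,
\begin{equation}\label{eq:lin}
\int\xi S\,D\bar a\simeq0,\qquad\int\xi SW\bar a_t\simeq0,\qquad\int\xi S\,(W_t+\bar a_{ij}D_{ij}W)\simeq0 .
\end{equation}

We start with the derivative $D_d\bar a$. Each $F\in\mathcal F$ is independent of $x_d$, so
\[
\int\frac{\xi S}{\bar m}\,D_d(P_\rho F)=\int D_d\Big(\frac{\xi S}{\bar m}\Big)(F-P_\rho F).
\]
The first factor on the right is $O(\tau_k/(r_km_k))$. Inserting $\varphi_k$ and using \eqref{eq:weak} and \eqref{eq:slow}, we see that the integral is $\simeq0$. Since $\bar mD_d\bar a=D_d(P_\rho(ma))-\bar aD_d(P_\rho m)$, this proves the first relation for $D_d\bar a$. For $j<d$, write
\[
D_j\bar a=\big(\{\rho,\bar a\}_{x_j}+D_j\rho\,D_d\bar a\big)/D_d\rho .
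\]
The second summand has just been treated. By \eqref{eq:jac}, the first produces the integrand $-\rho\{\xi S/D_d\rho,\bar a\}_{x_j}=O(\nu_k\tau_k/r_k)$.

For the second relation, let $f=W\rho-\rho^2D_dW/(2D_d\rho)$. Then
\[
f=O(r_k^2),\qquad f_t=O(\tau_k),\qquad D_df=WD_d\rho+O(r_k\tau_k).
\]
Hence $W\bar a_t=\{f,\bar a\}_t/D_d\rho+O(\nu_k\tau_k/r_k)$, and we apply \eqref{eq:jac} again.

For the third, the first relation and one integration by parts show that $\int\xi SWD^2\bar a\simeq0$. We may therefore replace $\bar a_{ij}D_{ij}W$ by $D_{ij}(\bar a_{ij}W)$. Since $\int G\cL(\xi S)=0$, the integral becomes
\[
-\int W\bar\cL(\xi S)=\int(G-W)\bar\cL(\xi S)+\int G(\bar a_{ij}-a_{ij})D_{ij}(\xi S).
\]
Both $\bar\cL(\xi S)$ and $D^2(\xi S)$ are $O(\tau_k/r_k^2)$. Inserting $\varphi_k$ and using \eqref{eq:W}, we obtain \eqref{eq:lin}.

Now put
\[
Y=\bar aDW,\qquad\Sigma=Y\cdot DW,\qquad L=\bar a_{ij}D_{ij}W,\qquad\Theta=\operatorname{tr}\big[(\bar aD^2W)^2\big]\ge\kappa^2|D^2W|^2 .
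\]
Using \eqref{eq:lin} and \eqref{eq:Wslow}, we compute
\begin{align*}
0&\simeq\int\xi\,\partial_t(W\Sigma)\simeq\int\xi\,(W_t\Sigma+2WY\cdot DW_t)\\
&\simeq-\int\xi W_t(\Sigma+2WL)\simeq\int\xi\,(L\Sigma+2WL^2).
\end{align*}
In the same way,
\begin{align*}
0&\simeq\int\xi\operatorname{div}(\Sigma Y)\simeq\int\xi\,(L\Sigma+2D_{ij}W\,Y_iY_j),\\
0&\simeq\int\xi\operatorname{div}\big(W(\bar aD^2W\,Y-LY)\big)\simeq\int\xi\,\big(D_{ij}W\,Y_iY_j-L\Sigma+W(\Theta-L^2)\big).
\end{align*}
The third derivatives of $W$ cancel in the last line. Adding the three relations with the factors $\frac32$, $-\frac12$, and $1$, we get
\[
\int\xi W(\Theta+2L^2)\simeq0 .
\]
We have $W\ge c\rho$ on $\supp\xi$, and $\xi=1$ on $3C^k$ for inner $k$. Together with \eqref{eq:bad}, this proves the lemma.
\end{proof}

\subsection{Flatness of the graph}

\begin{lem}\label{lem:beta}
We have $\sum_{\cK}\beta_k^2|Q^k|\le N+N\sum_{\cK}\gamma_k^2|Q^k|$.
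\end{lem}

\begin{proof}
By \eqref{eq:bad}, only good $k$ need to be considered. Let $r=4h_k$ and $\Gamma=\sum_{l\in\cK}(\gamma_l+\nu_l^*)1_{C^l}$. Put
\[
\Pi=Q_r(z_k)\times\{\psi(z_k)+(K+3)r\},\qquad B_k^2=\fint_{T_{(4K+8)r}(z_k)}\Gamma^2+\fint_{Q_r(z_k)}(s/r)^2 .
\]
Since $A$ is large, $\cS$ contains $\Pi$ and the vertical segments from $\Pi$ down to the heights $s(z)$. Let $\ell(x)$ be the first-order Taylor polynomial in $x$ of $W$ at the center of $\Pi$. Then $|D\ell|\le N$, and by \eqref{eq:Wslow},
\[
|W-\ell|+r|D_d(W-\ell)|\le NrB_k\quad\text{on }\Pi .
\]
In $\cS$ we have $h|D_{dd}W|\le N\Gamma$ and $|W|\le Nh$. Taylor's formula along the vertical segments therefore gives
\[
|\ell(x',\psi(z))|\le NrB_k+N\int_0^{(2K+3)r}\Gamma([z,h])\,dh+Ns(z),\qquad z\in Q_r(z_k).
\]
Thus the quadratic mean of $\ell(x',\psi(z))$ over $Q_r(z_k)$ is at most $NrB_k$. Since this function is the sum of $(D_d\ell)\psi$ and an affine function, $|D_d\ell|\,\beta_k\le NB_k$.

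If $B_k$ is smaller than a suitable constant, every cylinder that meets $\Pi$ is inner. Then $W\ge cr$ on $\Pi$, and so $\ell\ge cr/2$ on $\Pi$. On the other hand, $|\ell|\le NrB_k$ at some point of $\partial\Omega$ below $\Pi$. Hence $D_d\ell\ge c$, and $\beta_k\le NB_k$. If $B_k$ is not small, the same bound holds because $\beta_k\le K$.

Finally, by Fubini's theorem and \eqref{eq:por},
\[
\sum_kB_k^2|Q^k|\le N+N\int\frac{\Gamma^2}{h}\,dX\le N+N\sum_{l\in\cK}(\gamma_l+\nu_l^*)^2|Q^l| .
\]
The lemma follows, since $\{(\nu_l^*)^2\}$ is Carleson.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:nec}}]
The sum $\mathcal T=\sum_{\cK}\tau_k^2|Q^k|$ is finite. Lemmas \ref{lem:sq} and \ref{lem:beta} and the Cauchy--Schwarz inequality give $\mathcal T\le N+N\mathcal T^{1/2}$. Hence $\mathcal T\le N$, which proves \eqref{eq:goal2}.
\end{proof}

\appendix
\section{Adjoint solutions}\label{app}

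\begin{proof}[Proof of Lemma {\rm\ref{lem:m}}]
All functions in this proof are independent of $x_d$. The period map of the adjoint equation on the spatial torus is compact, strongly positive, and mass preserving. By the Krein--Rutman theorem it has a positive fixed point, and this gives $m$. For rapidly decaying $\varphi$,
\begin{equation}\label{eq:ddt}
\frac{d}{dt}\int m\varphi\,dx'=\int m\,\cL_0\varphi\,dx' .
\end{equation}

Center the balls at the origin, and let $A\ge1$. Put $g=1+(A+1)^2t-|x'|^2$ and $\varphi=e^{-\lambda t}g_+^3$. For $0\le t\le1$ and large $\lambda=\lambda_A$,
\[
\cL_0\varphi\le e^{-\lambda t}g_+(-\lambda g^2+N_Ag-24\kappa)\le0 .
\]
By \eqref{eq:ddt} and scaling,
\begin{equation}\label{eq:fw}
\int_{B'_{Ar}}m(t+r^2,x')\,dx'\le N_A\int_{B'_r}m(t,x')\,dx' .
\end{equation}
Next let
\[
M(t,r)=\int m(t,x')\exp\big(-(1+|x'|^2/r^2)^{1/2}\big)\,dx' .
\]
By \eqref{eq:ddt}, $|\partial_tM|\le Nr^{-2}M$. Thus $M(s,r)\sim M(t,r)$ for $|s-t|\le4r^2$, and for \eqref{eq:slice} it suffices to show that $M(t,r)\le NJ$, where $J=\int_{B'_r}m(t,x')\,dx'$.

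We select a scale as in \cite{FSa}. Let $N_0\ge2^d$ be at least the constant in \eqref{eq:fw} for $A=2$. Since $m$ is bounded, some integer $j\ge0$ maximizes $N_0^{-j}M(t,2^jr)$. Put $R=2^jr$. Apply \eqref{eq:fw} $j$ times with $A=2$ and once more with a general $A$. We find $s\in[t,t+2R^2]$ with $\int_{B'_{AR}}m(s,x')\,dx'\le N_AN_0^jJ$. Therefore
\[
M(t,R)\le NM(s,R)\le N_AN_0^jJ+Ne^{-A/2}M(t,2R)\le N_AN_0^jJ+NN_0e^{-A/2}M(t,R).
\]
For large $A$ the last term is absorbed, and $M(t,r)\le N_0^{-j}M(t,R)\le NJ$.

For \eqref{eq:rh}, take $Q=Q_1$ and $0\le g\in C_0^\infty(Q_1)$. Solve $\cL_0w=g$ in $Q_2$ with zero data on the parabolic boundary. The Aleksandrov--Krylov estimate gives $0\le w\le B:=N\|g\|_{L_d}$, and hence
\[
\cL_0(2B-w)^2\le-2Bg-2\kappa|Dw|^2 .
\]
Apply \eqref{eq:id} in $\R^d$ to $(2B-w)^2$, with $\varphi$ the square of a cut-off function. We get $\int mg\le NBm(Q_2)$, and \eqref{eq:rh} follows by duality and doubling.
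\end{proof}

\begin{proof}[Proof of Lemma {\rm\ref{lem:adj}}]
Normalize $m(C_1)=1$. For $Y\in C_1$, let $g$ be the Green function of $\cL_0$ in $\R\times\{|x|<3\}$ with $\cL_0g=\delta_Y$. Apply \eqref{eq:id} to $g$, with $\varphi$ supported in $C_{1/2}(Y)$ and equal to one in $C_{1/4}(Y)$. By \eqref{eq:cacc} and the Harnack inequality for $g$,
\[
G(Y)\le N\sup_{C_{3/4}(Y)\setminus C_{1/8}(Y)}g\ \int_{C_2}G\le Ng(3,0)\int_{C_2}G .
\]
After the time of $Y$, the integral $\int_{|x|<3}Gg\,dx$ is nonincreasing in $t$. Thus, for $4\le t\le15$,
\[
G(Y)\ge c\,g(3,0)\int_{|x|<2}G(t,x)\,dx .
\]
Taking $G=m$ in these two inequalities and using \eqref{eq:slice}, we see that $g(3,0)\sim m(Y)$. Hence
\[
c\int_{|x|<2}G(t,x)\,dx\le w(Y)\le N\int_{C_2}G .
\]
The upper bound, translated to $C_1(9,0)$, and the lower bound, integrated over $5<t<13$, give the Harnack inequality. It also applies to $\pm(w-\text{const})$ wherever this function is nonnegative. The H\"older estimate now follows from the upper bound and the usual reduction of oscillation.
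\end{proof}

\end{document}
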